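\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\D{\mathcal D}
\def\L{\mathcal L}
\def\C{\mathcal C}
\def\K{\mathcal K}
\def\V{\mathcal V}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\G{\mathfrak G}
\def\Ham{\mathsf H}
\def\Lie{\pounds}
\def\Op{\operatorname{Op}}
\def\supp{\operatorname{supp}}
\def\p{\partial}
\def\eps{\varepsilon}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{MP}{Main Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity of Kerr--Newman from infinity]{On the rigidity of charged black holes that are stationary only near infinity: small perturbations of the non-extremal Kerr--Newman family}
\author{Claude}
\date{Autonomous unpublished manuscript}

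\begin{abstract}
We prove a uniqueness theorem for Kerr--Newman black holes that does not assume a stationary exterior. Suppose that a smooth Einstein--Maxwell space-time stays close to a non-extremal Kerr--Newman solution for all time, and is stationary in some neighborhood of infinity, however remote. Then the stationary Killing field extends through the photon region and the horizon, and the domain of outer communication is Kerr--Newman. The theorem covers the full non-extremal range and makes no separate assumption on the horizon. The main step is linear: on such a time-dependent background, every bounded solution of the linearized equations that vanishes far away is pure gauge.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction: the statement of the main result}

An \emph{Einstein--Maxwell space-time} is a Lorentzian four-manifold $(\M,g)$ with a real 2-form $H$ such that
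\[
R_{ab}=2H_{ac}H_b{}^c-\tfrac12g_{ab}H_{cd}H^{cd},\qquad dH=0,\qquad \nabla^aH_{ab}=0 .
\]
By a \emph{symmetry} we mean a Killing field $X$ with $\Lie_XH=0$.

An isolated black hole is expected to settle down, and the uniqueness theorems identify the final state, provided that it is stationary. In the analytic class they go back to Hawking, Carter, Robinson, Mazur and Bunting; see \cite{CCH,Co}. The smooth theory began with Ionescu and Klainerman \cite{IK}, and with the theorem of Alexakis, Ionescu and Klainerman on perturbations of Kerr \cite{AIK}. Our starting point is its charged counterpart, due to Lai, Li and Yu \cite{LLY}: a stationary black hole with a rotating bifurcate horizon is Kerr--Newman if Wong's tensors \cite{Wo} are small.

The smallness has recently been removed. Radu \cite{Ra} replaced it in vacuum by a non-trapping condition. Huang, Li, Li and Zhu \cite{HLLZ} obtained Kerr uniqueness under global regularity and maximal-slice hypotheses. Alexakis \cite{Al} treated rotating vacuum and electrovacuum black holes under conditions on the ergoregion. Han, Khuri, Weinstein and Xiong \cite{HKWX} treated axisymmetric configurations with several horizons.

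All these results assume a stationary Killing field $T$ on the whole exterior. The physical reason for stationarity, the absence of radiation, is known to give much less. Under suitable asymptotic expansions, time-periodic and non-radiating solutions are stationary \emph{in a neighborhood of infinity}. This was proved by Alexakis and Schlue \cite{AS} in vacuum and by Toal\'a-Enr\'iquez \cite{To} in electrovacuum, after work in the analytic class \cite{BST}. The two theories are separated by the following question.

\begin{question}\label{Q}
If a black hole space-time is stationary near infinity, does the symmetry extend to the whole exterior?
\end{question}

Symmetries extend across strongly null convex hypersurfaces \cite{Gi}, so $T$ can be brought inward as far as the photon region. There null convexity fails. The stationary theory overcomes this failure by $T$-conditional pseudo-convexity, which presupposes $T$. We answer Question \ref{Q} near the Kerr--Newman family by a different method.

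\subsection{The Kerr--Newman family}
Fix $M>0$ and $a,q$ with $a^2+q^2<M^2$. Put $\rho^2=r^2+a^2\cos^2\theta$ and $\Delta=r^2-2Mr+a^2+q^2=(r-r_-)(r-r_+)$, with $r_-<r_+$. In ingoing coordinates $(v,r,\theta,\phi)$, with $e=dv-a\sin^2\theta\,d\phi$,
\[
g_0=-\frac{\Delta}{\rho^2}e^2+2e\,dr+\rho^2d\theta^2+\frac{\sin^2\theta}{\rho^2}\big(a\,dv-(r^2+a^2)d\phi\big)^2,\qquad H_0=-d\Big(\frac{qr}{\rho^2}\,e\Big).
\]
We write $\kappa=\Delta'(r_+)/(2(r_+^2+a^2))$ and $\omega=a/(r_+^2+a^2)$. The vector field $Y=\p_r$ of these coordinates is null and geodesic for $g_0$. We call its integral curves \emph{radial lines}.

Fix $r_0\in(r_-,r_+)$ and let $\Omega=\{r\ge r_0\}$. Unless stated otherwise, components and derivatives $\p$ refer to the Cartesian coordinates
\[
t=v-r,\qquad x=r(\sin\theta\cos\phi,\sin\theta\sin\phi,\cos\theta).
\]
The covector $dt$ is time-like on $\Omega$. We write $\|\cdot\|_{C^j(c)}$ for the $C^j$ norm on $\{r\ge c\}$. We say that a field is in $C_b^\infty$ if each of its derivatives is bounded, uniformly in $t$, on every bounded range of $r$.

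\subsection{The linearized equations}
Let $(g,H)$ be a solution. A pair $u=(h,\alpha)$ of a symmetric 2-tensor and a 1-form describes the variation $(g+h,H+d\alpha)$. Put
\[
G(u,u')=\tfrac12h^{ab}\check h'_{ab}+4\alpha^a\alpha'_a,\qquad \check h=h-\tfrac12(\operatorname{tr}h)g .
\]
Define the operator $\L$ by writing the second variation of the action $\int(R-H_{ab}H^{ab})\,d{\rm vol}_g$ as $\int G(\L u,u')\,d{\rm vol}_g$. Then $\L u=0$ is the linearized Einstein--Maxwell system, and $\L$ is formally symmetric with respect to $G$.

For a pair $\Xi=(X,\lambda)$ of a vector field and a function, let
\[
\D\Xi=(\Lie_Xg,\ \iota_XH+d\lambda).
\]
By covariance, $\L\D=0$. If $\D\Xi=0$, then $X$ is a symmetry. We identify $X$ with a 1-form, and we write $\L_0,\D_0$ for the operators of $(g_0,H_0)$.

\subsection{The global rigidity of Kerr--Newman black holes}
Let $(g,H)$ be a smooth Einstein--Maxwell solution on $\Omega$. We make two assumptions.
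\begin{itemize}
\item[($\mathbf A_1$)] (Stationarity near infinity) For some $R'$ there is a symmetry $T$ on $\M^{end}=\{r>R'\}$, and $|T-\p_t|+r|\p T|\to0$ as $r\to\infty$, uniformly in $t$.
\item[($\mathbf A_2$)] (Perturbation of a Kerr--Newman black hole) $(g,H)\in C_b^\infty$, and on $\Omega$
\[
\sum_{|I|\le k}r^{|I|}\big(r|\p^I(g-g_0)|+r^2|\p^I(H-H_0)|\big)\le\eps .
\]
\end{itemize}
The domain of outer communication is $\E=I^+(\M^{end})\cap I^-(\M^{end})$.

\begin{MT}
There are $k$ and $\eps_0>0$, depending only on $M,a,q,r_0$, with the following property. If $\mathbf A_1$ and $\mathbf A_2$ hold with $\eps\le\eps_0$, then $T$ extends to a symmetry on all of $\Omega$, and $\E$ is isometric to the domain of outer communication of a non-extremal Kerr--Newman space-time.
\end{MT}

The constant $\eps_0$ does not depend on $R'$, and the perturbation is not assumed to decay as $t\to\pm\infty$. In particular, \emph{a time-periodic solution which is close to Kerr--Newman over one period, and is stationary near infinity, has a Kerr--Newman exterior}. Stationarity near infinity is what \cite{AS,To} derive from periodicity under their asymptotic hypotheses. The vacuum case $H=0$, $q=0$ is included.

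Compared with \cite{LLY}, we drop the global Killing field, the bifurcation sphere and the assumption that the horizon is non-expanding. The first of these is also assumed in \cite{Ra,HLLZ,Al,HKWX}. Our result is perturbative, so it does not contain those theorems. Also, Wong's tensors are built from $T$ and are not available here. We therefore measure closeness on the metric, with more derivatives than \cite{LLY} and including a collar inside the horizon.

The Main Theorem follows from a linear statement. Here $R$ is a large radius, depending only on $M,a,q$, which is fixed in Section \ref{s:flow}.

\begin{MP}
Assume $\mathbf A_2$ with $k$ large and $\eps$ small. If $u\in C_b^\infty(\Omega)$ solves $\L u=0$ and vanishes for $r\ge R+1$, then $u=\D\Xi$ for some $\Xi\in C_b^\infty(\Omega)$ which vanishes for $r\ge R+1$.
\end{MP}

On Kerr--Newman itself this is a consequence of Holmgren's theorem and the red-shift. To pass to smooth time-dependent perturbations we need compactness, that is, a gain of regularity modulo gauge at the trapped set. We obtain it in an elliptic gauge, in which the indefinite form $G$ is positive on the polarizations that propagate. Mode stability, for which see \cite{Hi3}, is not used.

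The estimate at the trapped set adapts Dyatlov's two-commutator argument \cite{D2}, which Hintz \cite{Hi2} extended to asymptotically stationary metrics. Tensor-valued waves were treated by another device in \cite{Hi1}. At the horizon we use a radial point estimate as in \cite{Va}. The description of the geodesic flow follows the Kerr case \cite{D1}; see also \cite{CM}.

Throughout, $A\lesssim B$ means $A\le CB$ with $C$ independent of $\eps$, of the solution and of translations in $t$. We fix radii $r_0<r_1<r_2<r_3<r_+$.

\section{Geometric preparations: gauge and null geodesics}

\subsection{The structure of the linearized operator}
Let $\D^\dagger$ be the formal adjoint of $\D$ with respect to $G$ and the form $X^aX'_a+4\lambda\lambda'$. Let $\D^*$ be the adjoint with respect to the Euclidean products of Cartesian components. Put
\[
W=\L-\D\D^\dagger,\qquad \C=(\D^\dagger,\D^*).
\]
We write $\sigma_A(\xi)$ for the principal symbol of an operator $A$.

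\begin{lemma}\label{l:alg}
\begin{itemize}
\item[(i)] $W$ is formally $G$-symmetric, and both $W$ and $-\D^\dagger\D$ have principal part $\Box_g$.
\item[(ii)] $\sigma_\D(\xi)$ is injective for $\xi\ne0$. If $\xi$ is not null, then $\ker\sigma_\L(\xi)\subset\operatorname{ran}\sigma_\D(\xi)$.
\item[(iii)] If $\xi\neq0$ is null, the Hermitian form $G$ is positive definite on $\ker\sigma_\C(\xi)$.
\end{itemize}
\end{lemma}
\begin{proof}
Up to terms of lower order,
\[
\L u=\big(\Box h_{ab}-2\nabla_{(a}\nabla^c\check h_{b)c},\ \Box\alpha-d\operatorname{div}\alpha\big),\qquad \D^\dagger u=-(\operatorname{div}\check h,\operatorname{div}\alpha),
\]
and $\sigma_\D(\xi)\Xi=i(\xi\otimes X+X\otimes\xi,\lambda\xi)$. This gives (i) and (ii).

For (iii), take a null frame with $e_4=\xi^\sharp$. On $\ker\sigma_{\D^\dagger}$ we have $\check h(e_4,\cdot)=0$ and $\alpha(e_4)=0$. Hence
\[
G(u,\bar u)=\tfrac12|\hat h|^2+4|\alpha_1|^2+4|\alpha_2|^2,
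\]
where $\hat h$ is the trace-free part of $\check h_{AB}$, $A,B=1,2$. So $G\geq0$ on this nine-dimensional space, with a five-dimensional null space. That null space contains $\operatorname{ran}\sigma_\D$, because $\sigma_{\D^\dagger\D}(\xi)=0$. The two are therefore equal. Finally, $\ker\sigma_{\D^*}$ meets $\operatorname{ran}\sigma_\D$ only in zero.
\end{proof}

If $\D\Xi=(h,\alpha)$, the usual prolongation of the Killing equation reads
\begin{equation}\label{prol}
\nabla^2X=Riem*X+\nabla h*1,\qquad d\lambda=\alpha-\iota_XH,
\end{equation}
where $*$ denotes linear combinations of contractions. This is an ODE for $(X,\nabla X,\lambda)$ along radial lines. Let $\G$ be the space of all $\Xi\in C_b^\infty(\Omega)$ that vanish for $r\ge R+3$. Integrating \eqref{prol} inward gives
\begin{equation}\label{korn}
\|\Xi\|_{C^2(c)}\lesssim\|\D\Xi\|_{C^1(c)},\qquad \Xi\in\G,\quad c\ge r_0 .
\end{equation}

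\subsection{The null geodesics of Kerr--Newman}\label{s:flow}
Write $\xi=\sigma\,dv+\xi_rdr+\xi_\theta d\theta+m\,d\phi$. Let $p=\rho^2g^{-1}(\xi,\xi)$, with Hamilton field $\Ham_p=\{p,\cdot\}$. For $g_0$,
\[
p_0=\Delta\xi_r^2+2\Pi\xi_r+Q,\qquad \Pi=(r^2+a^2)\sigma+am,\qquad Q=\xi_\theta^2+\Big(a\sigma\sin\theta+\frac m{\sin\theta}\Big)^2 .
\]
The functions $\sigma,m,Q$ are conserved, and
\begin{equation}\label{PiQ}
|\Pi-\sigma\rho^2|\le|a|\sqrt Q .
\end{equation}
Let $\Sigma_0$ be the future-directed component of $\{p_0=0,\ \xi\neq0\}$. On $\Sigma_0$ we have $\xi_r\ge0$, and $\Pi<0$ where $r>r_+$. Along the flow on $\Sigma_0$,
\[
\dot r=2(\Delta\xi_r+\Pi),\qquad \dot r^2=4F(r),\qquad \ddot r=2F'(r),\qquad F=\Pi^2-\Delta Q .
\]
Define the conormal set of the horizon and the trapped set by
\[
\Lambda=\{r=r_+,\ \xi=\xi_rdr,\ \xi_r>0\},\qquad \K=\Sigma_0\cap\{r>r_+,\ \dot r=\ddot r=0\}.
\]

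\begin{lemma}\label{l:flow}
\begin{itemize}
\item[(i)] $\K$ is compact modulo dilations and translations in $t$, and $\sigma<0$ on $\K$. Near $\K$ there are smooth $t$-independent functions $\psi_\pm$ of degree $0$ and $\mu_0>0$ of degree $1$ such that $\K=\{p_0=\psi_+=\psi_-=0\}$ and
\[
\Ham_{p_0}\psi_\pm=\mp\mu_0\psi_\pm,\qquad \{\psi_+,\psi_-\}=\mu_0/\sigma^2 .
\]
\item[(ii)] A backward trajectory in $\Sigma_0$ over $\Omega$ either reaches arbitrarily large $r$, or enters every conic neighborhood of $\Lambda$, or converges to $\K$. For points near $\K$, the last alternative requires $\psi_+=0$.
\item[(iii)] Let $\K'$ be the quotient of $\K$ by dilations and translations in $t$, with the flow parametrized by $t$. For every $\beta>0$, the differential of this flow is $O(e^{\beta|t|})$.
\end{itemize}
\end{lemma}
\begin{proof}
For $r>r_+$ let $\V=\Pi^2/\Delta$. At a critical point of $\V$ with $\Pi\ne0$ we have $4r\sigma\Delta=\Pi\Delta'$, and hence
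\begin{equation}\label{Vpp}
\V''=\frac{2\Pi^2}{\Delta^2}\Big(\frac{(r-M)^2}{\Delta}-\frac Mr\Big)>0 .
\end{equation}

(i) On $\K$ we have $\V'=0$ and $\V=Q$. Thus $\sigma<0$ and
\[
|\Pi|=\frac{2r\Delta|\sigma|}{r-M},\qquad \sqrt Q=\frac{2r\sqrt\Delta\,|\sigma|}{r-M},\qquad \xi_r=\frac{2r|\sigma|}{r-M}.
\]
These identities contradict \eqref{PiQ} when $r$ is large or close to $r_+$. This proves compactness.

Near $\K$, let $\hat r(\sigma,m)$ be the nearby critical point of $\V$, and put
\[
\eta=\frac{\Delta\xi_r+\Pi}{\sqrt\Delta},\qquad \zeta=\operatorname{sgn}(r-\hat r)\sqrt{\V(r)-\V(\hat r)} .
\]
By \eqref{Vpp}, $\zeta$ is smooth and $\{\eta,\zeta\}=\sqrt\Delta\,\p_r\zeta>0$. We have $p_0=\eta^2-\zeta^2+(Q-\V(\hat r))$, and the last term Poisson commutes with $\eta$ and $\zeta$. Take $\psi_\pm=(\eta\mp\zeta)/|\sigma|$ and $\mu_0=2\{\eta,\zeta\}$.

(ii) In $\{r\le r_+\}\setminus\Lambda$ we have $\dot r<0$. For $r<r_+$ this holds because $dr$ is time-like. At $r=r_+$, the equation $\dot r=0$ gives $\Pi=Q=0$, so $\sigma=0$ by \eqref{PiQ}. In particular, backward trajectories stay over $\Omega$.

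Consider one which is not in $\Lambda$ and on which $r$ is bounded. If $\xi_r$ is unbounded, the direction of $\xi$ accumulates at $dr$, because $\sigma,m,Q$ are constant. As $dr$ is null only at $r_+$, this is the second alternative.

Otherwise the limit set modulo $t$ is compact, invariant and disjoint from $\Lambda$. At the minimum of $r$ on it we have $\dot r=0$, so it lies in $\{r>r_+\}$. A bounded solution of $\ddot r=2F'(r)$ either oscillates periodically or tends to an equilibrium. An oscillation would give a local maximum of $\V$ with $\Pi\ne0$, contrary to \eqref{Vpp}. So the trajectory converges to $\K$.

Suppose that it starts near $\K$. By \eqref{Vpp}, $\V$ has at most one critical point on an interval where $\Pi\neq0$. Hence $r$ tends monotonically to $\hat r$ and $Q=\V(\hat r)$. This forces $\eta=\zeta$.

(iii) Normalize $\sigma=-1$. Then $\K'$ is the hypersurface $Q=\V(\hat r)$ in $T^*S^2$, with the Hamilton flow of $Q-\V(\hat r)$ up to a time change. Here $\V(\hat r)$ depends only on $m$.

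Suppose that $dQ$ and $dm$ are independent on the closure of an orbit. These two differentials are invariant, and so are the two Hamilton fields, which span their common kernel. The linearized flow therefore grows at most linearly.

Since $Q>0$ on $\K$, dependence can only occur off the poles, at points where $\xi_\theta=0$ and either $\cos\theta=0$ or $m^2=a^2\sin^4\theta$. Let $c=Q-(a\sigma+m)^2$, which equals $\cos^2\theta\,(m^2/\sin^2\theta-a^2)$ when $\xi_\theta=0$. Then
\[
F=r^4+(a^2-m^2-c)r^2+(2Mr-q^2)Q-a^2c .
\]
This is positive for $r>r_+$ if $c\le0$ and $m^2\le a^2$. So the only dependent points on $\K'$ are equatorial circles with $m^2>a^2$. They are non-degenerate minima of $Q$ in $(\theta,\xi_\theta)$ at fixed $m$. Hence no other orbit accumulates on them, and the linearized flow along them also grows at most linearly.

A time change preserves polynomial growth. Thus each point has a positive time $\tau$ at which the differential has norm less than $e^{\beta\tau}$, and likewise backward. Compactness and the chain rule make the bound uniform.
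\end{proof}

We now fix $R$ so large that the following hold for $g_0$, and hence for $g$ when $\eps$ is small:
\begin{itemize}
\item $\p_t$ is time-like for $r\ge R/2$;
\item $\nabla^2r(X,X)\ge|X|^2/(4r)$ for $r\ge R$ and all null $X$ with $Xr=0$.
\end{itemize}
We also require that $\K$ lies over $\{r<R\}$.

\subsection{The unstable manifold of the perturbed flow}
The next lemma is a case of the persistence theory of Fenichel \cite{Fe}. We include the proof because the perturbation depends on time.

\begin{lemma}\label{l:unst}
Given $l$, let $k$ be large and $\eps$ small. On a fixed conic neighborhood of $\K$ there are functions $\psi,\mu,\varpi$ of degrees $0,1,-1$, bounded in $C^l$ uniformly in $t$, such that
\[
\Ham_p\psi=-\mu\psi+\varpi p .
\]
The differences $\psi-\psi_+$ and $\mu-\mu_0$ are $O(\eps)$ in $C^l$.
\end{lemma}
\begin{proof}
Parametrize future null directions by $t$, $x$ and the direction of the spatial part of $\xi$. The geodesic flow becomes a time-dependent ODE on a five-manifold, $O(\eps)$-close to the autonomous one for $g_0$. Near $\K'$ use coordinates $(y,z)$, where $z=\psi_+|_{\Sigma_0}$ and $y$ ranges over $\Gamma=\{\psi_+=0,\ |\psi_-|\le\delta_1\}$ for a small $\delta_1$. The ODE is
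\[
y'=U(t,y,z),\qquad z'=S(t,y,z),\qquad S=-c(y,z)z+O(\eps),\quad c\ge c_0>0 .
\]
The unperturbed backward flow maps $\Gamma$ into itself and converges to $\K'$. Its differential on $\Gamma$ is $O(e^{\beta|t|/2})$ for any $\beta>0$, by Lemma \ref{l:flow}(i) and (iii). Averaging a metric along this flow with the weight $e^{-2\beta|t|}$ over a long interval gives a metric on $\Gamma$ whose backward expansion rate is at most $\beta$. Choose $(l+4)\beta<c_0/2$.

Solve
\begin{equation}\label{graph}
\p_tf+U(t,y,f)\cdot\p_yf=S(t,y,f),\qquad f|_{t=-n}=0 .
\end{equation}
No boundary condition is needed, since $U$ points out of $\Gamma$. Along characteristics, $|f|'\le-c_0|f|+C\eps$. As long as $\|f\|_{C^{l+4}(\Gamma)}\le1$, differentiating \eqref{graph} gives, for $1\le j\le l+4$,
\[
|\nabla^jf|'\le\big(-c_0+j\beta+C\eps+C\|f\|_{C^1}\big)|\nabla^jf|+C\big(\eps+\|f\|_{C^{j-1}}\big).
\]
By induction on $j$ and continuity, the solution exists for all $t\ge-n$ and $\|f\|_{C^{l+4}}\lesssim\eps$. The equation bounds the time derivatives in the same way. A subsequence converges, as $n\to\infty$, to a solution on $\mathbb R\times\Gamma$ of size $O(\eps)$ in $C^{l+3}$.

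By \eqref{graph} and Taylor's formula, $(z-f)'=-(c+O(\eps))(z-f)$. This defines $\psi=z-f$ and $\mu$ on $\{p=0\}$. Extend $\psi-\psi_+$ and $\mu-\mu_0$ off this set independently of the $dt$ component of $\xi$. Division by $p$ gives $\varpi$.
\end{proof}

\section{The study of the linearized equations}

This section proves the following gain of regularity.

\begin{proposition}\label{p:reg}
Given $j$, let $k$ be large and $\eps$ small. If $u\in C_b^\infty(\Omega)$ solves $\L u=0$ and vanishes for $r\ge R+2$, there is $\Xi\in\G$ with
\[
\|u-\D\Xi\|_{C^j(r_2)}\lesssim\|u\|_{C^0(r_0)} .
\]
\end{proposition}

We use pseudo-differential operators on $\mathbb R^4$ whose symbol estimates are uniform in $(t,x)$. Coefficients are extended from $r_0\le r\le R+5$ with bounded derivatives, and homogeneous symbols are cut off near $\xi=0$. We write $\|\cdot\|_\nu$ for the $H^\nu(\mathbb R^4)$ norm.

We need the symbol calculus, the sharp G\aa rding inequality for systems, microlocal elliptic estimates, and H\"ormander's propagation estimate for systems with real scalar principal symbol; see \cite[Chapters 18, 23, 26]{Ho} and \cite[Appendix E]{DZ}. Each involves finitely many derivatives of the symbols. They therefore apply to $\psi,\mu,\varpi$ when $l$ is large, with constants controlled by $\mathbf A_2$ when $k$ is large.

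Propagation for a bounded time is stable under small changes of $p$. We may thus check its hypotheses on the flow of $p_0$. Estimates global in $t$ follow by summing the squares of local ones over translates.

\subsection{The elliptic gauge}
By Lemma \ref{l:alg}(ii), $\D^*\D$ is elliptic. Let $\Theta$ be a real parametrix of sufficiently high order, with kernel supported very near the diagonal. Let $\chi_0(r)$ vanish near $r\leq r_0$ and equal $1$ for $r\ge(r_0+r_1)/2$. Define
\[
\Xi=\Theta\D^*(\chi_0u)\in\G,\qquad w=\varrho\,(\chi_0u-\D\Xi),\qquad \varrho=\frac1{\cosh\gamma(t-t_0)},\qquad E=\|\varrho\chi_0u\|_0 .
\]
Here $t_0$ is arbitrary and $\gamma\in(0,1]$ is chosen later. Until the last step, constants are independent of both.

The field $w$ is real, lies in every $H^\nu$, vanishes for $r\ge R+3$, and satisfies $\|w\|_0\lesssim E$. We write $O(E)$ for terms bounded by $E$ in a Sobolev space of any fixed order. For $r>(r_0+r_1)/2$,
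\[
\L w=\gamma L_1w,\qquad \D^*w=\gamma L_0w+O(E),
\]
where $L_i$ are differential operators of order $i$ with bounded coefficients.

The first equation says that $\D\D^\dagger w=-(W-\gamma L_1)w$. Apply $\Theta\D^*$. Since $W$ has scalar principal part, $\D^*W-\Box\D^*$ has order two, and the second equation controls $\Box\D^*w$. We obtain $\D^\dagger w=Jw+O(E)$ on $\{r\geq r_1\}$, where $J$ is a uniformly bounded operator of order \emph{zero}. Hence on $\{r\ge r_1\}$
\begin{equation}\label{Pw}
Pw=O(E),\qquad P=-\rho^2(W-\gamma L_1+\D J),\qquad \C w=(\text{order }0)\,w+O(E).
\end{equation}
The principal symbol of $P$ is $p\cdot{\rm Id}$. Because $w$ is real, estimates near $-\Sigma_0$ follow from those near $\Sigma_0$ by conjugation.

\subsection{The estimate away from the trapped set}
Let $\chi$ be an even cutoff with $\chi=1$ on $[-1,1]$, $\chi=0$ outside $(-2,2)$, and $z\chi'(z)\le0$.

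\begin{lemma}\label{l:away}
There is $\nu_0$ such that the following holds for each $\nu\ge\nu_0$ and small $\eps$. Let $B$ have order zero and be microsupported in a fixed closed, conic, $t$-invariant set over $\{r_1<r\le R+4\}$. Suppose that no backward $p_0$-trajectory from this set converges to $\pm\K$. Then $\|Bw\|_\nu\lesssim E$.
\end{lemma}
\begin{proof}
Near $\Lambda$ we have $\Ham_{p_0}\xi_r=-\Delta'\xi_r^2-4r\sigma\xi_r\le-c\,\xi_r^2$ and $\Ham_{p_0}r=2\Delta\xi_r+2\Pi$. For large $C_1$, the function
\[
\vartheta=(r-r_+)^2+C_1(\sigma^2+Q)/\xi_r^2
\]
is comparable to the squared distance from $\Lambda$, and it satisfies $\Ham_{p_0}\vartheta\ge c\,\xi_r\vartheta$ there.

Fix a small $\vartheta_0$, and let $b=\chi(\vartheta/\vartheta_0)^2\xi_r^{2\nu-1}$. For small $\eps$ we still have $\Ham_p\vartheta>0$ where the cutoff is not constant. Therefore
\[
-\Ham_pb\ge c'(2\nu-1)\chi(\vartheta/\vartheta_0)^2\xi_r^{2\nu}.
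\]
Compute $\operatorname{Im}\langle Pw,\Op(b)w\rangle$. The first-order symbol of $P-P^*$ is bounded independently of $\nu$, so $-\Ham_pb$ dominates its contribution for $\nu\geq\nu_0$. With $A=\Op(\chi(\vartheta/\vartheta_0))$, the sharp G\aa rding inequality gives
\[
\|Aw\|_\nu\lesssim\|\tilde Aw\|_{\nu-1/2}+E,
\]
where $\tilde A$ is a slightly larger cutoff.

The backward flow carries the microsupport of $\tilde A$ into $\{\vartheta<\vartheta_0\}$ in bounded time. So $\|\tilde Aw\|_{\nu-1/2}\lesssim\|Aw\|_{\nu-1/2}+E$, and interpolation yields $\|Aw\|_\nu\lesssim E$.

By Lemma \ref{l:flow}(ii) and compactness, the characteristic points in the microsupport of $B$ flow backward, in bounded time, into $\pm\{\vartheta<\vartheta_0\}$ or into $\{r>R+3\}$. In the latter region $w=0$. Propagation and ellipticity finish the proof.
\end{proof}

\subsection{The estimate at the trapped set}
Fix $s>\max(j+2,\nu_0)$ and a small $\delta_0$. Near $\K$ define nested cutoffs
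\[
a_i=\chi\Big(\frac{\psi_+}{4^i\delta_0}\Big)\chi\Big(\frac{\psi_-}{4^i\delta_0}\Big)\chi\Big(\frac{p_0}{4^i\delta_0\sigma^2}\Big),\qquad A_i=\Op(a_i),\qquad 0\le i\le4 .
\]
Let $\chi_2(r)$ be supported in $\{r>r_1\}$ and equal $1$ for $r\ge r_2$. Put $N=\|\chi_2w\|_s$. Lemmas \ref{l:flow}(ii) and \ref{l:away}, with propagation, give
\begin{equation}\label{N}
N\lesssim\|A_0w\|_s+E .
\end{equation}

Since $\sigma$ and $p_0$ are conserved, Lemma \ref{l:flow}(i) gives
\begin{equation}\label{inout}
-\Ham_{p_0}(a_i^2)=e_i^{\rm out}+e_i^{\rm in},\qquad e_i^{\rm out}\ge0,\qquad \supp e_i^{\rm in}\subset\{|\psi_+|\ge\delta_0\}.
\end{equation}
On $\supp e^{\rm in}_i$, Lemma \ref{l:away} bounds $w$ in $H^{s+1}$ by $E$.

Let $\tilde G$ be the matrix of $\rho^{-2}|\det g|^{1/2}G$. Put $|f|_\nu=\|A_2f\|_\nu+\|f\|_0$. The next lemma says that $P$ behaves like a symmetric scalar operator on fields which nearly satisfy the constraints $\C f=0$.

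\begin{lemma}\label{l:energy}
Let $b$ be a fixed real symbol of order $2\nu-1$ supported in $\supp a_1$, and let $d=0$ or $d=\mu$. Suppose that
\[
2db-\Ham_pb=e+e',\qquad e\ge0,
\]
with $e,e'$ supported in $\supp a_1$. For $f\in H^\infty$ put
\[
R_f=\|A_2(P-i\Op(d))f\|_{\nu-1}+\|A_2\C f\|_{\nu-1}.
\]
Then
\[
\operatorname{Re}\langle\Op(e)f,f\rangle\lesssim|\langle\Op(e'\tilde G)f,f\rangle|+\gamma|f|_\nu^2+|f|_\nu R_f+R_f^2+|f|_{\nu-1/2}^2 .
\]
\end{lemma}
\begin{proof}
Let $B$ be a symmetric scalar quantization of $b$. The quantity $\operatorname{Im}\langle\tilde G(P-i\Op(d))f,Bf\rangle$ is bounded by $|f|_\nu R_f$ and lower-order terms. We expand it using \eqref{Pw}.

The operator $-\tilde G\rho^2W$ is symmetric, with principal symbol $p\tilde G$. Together with $d$, it contributes the symbol
\[
-\tfrac12(2db-\Ham_pb)\tilde G+\tfrac12p\{\tilde G,b\}.
\]
The multiple of $p$ is estimated through $Pf$, and is bounded by $|f|_{\nu-1/2}(R_f+|f|_{\nu-1/2})$. The term $\gamma L_1$ contributes at most $C\gamma|f|_\nu^2$, up to lower order.

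In the term $\D J$ we move $\D$ to the other side, where it becomes $\D^\dagger$. This gives a pairing of $Jf$ with $B\D^\dagger f+[\D^\dagger,B]f$. The commutator has order $2\nu-1$. So this term is bounded by $|f|_\nu R_f+|f|^2_{\nu-1/2}$.

We have proved the inequality with $e\tilde G$ in place of $e$ on the left. By Lemma \ref{l:alg}(iii) and compactness, for small $\delta_0$ and $\eps$,
\[
\tilde G+C|\xi|^{-2}\sigma_\C^*\sigma_\C\ge c\,{\rm Id}\qquad\text{on }\supp a_2 .
\]
Multiply by $e$ and apply the sharp G\aa rding inequality. The added term costs $R_f^2$ and lower-order terms.
\end{proof}

Let $\Phi$ be a symmetric quantization of $a_4\psi$, with $\psi$ from Lemma \ref{l:unst}, and put $w_+=\Phi w$. This field is one derivative smoother than $w$.

\begin{lemma}\label{l:wplus}
If $\eps$ and $\gamma$ are small, then $|w_+|_{s+1}\lesssim N+E$.
\end{lemma}
\begin{proof}
Where $a_4=1$, the commutator $[P,\Phi]$ has principal symbol $-i\Ham_p\psi=i\mu\psi-i\varpi p$. The commutator $[\C,\Phi]$ has order zero. Hence \eqref{Pw} gives
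\begin{equation}\label{eqwplus}
\|A_3(P-i\Op(\mu))w_+\|_s+\|A_3\C w_+\|_s\lesssim N+E .
\end{equation}
Apply Lemma \ref{l:energy} with $\nu=s+1$, $d=\mu$ and $b=a_1^2|\sigma|^{2s+1}$. By \eqref{inout} we may take
\[
e=(2\mu_0a_1^2+e_1^{\rm out})|\sigma|^{2s+1},\qquad e'=e_1^{\rm in}|\sigma|^{2s+1}+O(\eps).
\]
The result is
\[
\|A_1w_+\|_{s+1}^2\lesssim(\eps+\gamma)|w_+|_{s+1}^2+|w_+|_{s+1}(N+E)+(N+E)^2+|w_+|_{s+1/2}^2 .
\]

Consider a characteristic point of $\supp a_2$. If $|\psi_+|\ge\delta_0$ there, Lemma \ref{l:away} applies. Otherwise $|\psi_-|$ decreases along the backward flow. In bounded time, and without leaving $\{a_3=1\}$, the point reaches $\{a_1=1\}$ or $\{|\psi_+|=\delta_0\}$. So propagation for \eqref{eqwplus} gives
\[
|w_+|_{s+1}\lesssim\|A_1w_+\|_{s+1}+N+E .
\]
Combine the two inequalities, interpolate the $H^{s+1/2}$ norm, and absorb.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:reg}]
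Let $\delta>0$ be small. We estimate $w$ separately for $|\psi_-|\le\delta$ and for $|\psi_-|\ge\delta$.

\emph{Step 1.} Let $B$ be a symmetric quantization of
\[
b=\delta\arctan(\psi_-/\delta)\,a_0^2|\sigma|^{2s+1}.
\]
We use the identity $2\operatorname{Im}\langle w_+,Bw\rangle=\langle i[\Phi,B]w,w\rangle$. On $\supp a_0$ we have $\{\psi,\psi_-\}\ge c/|\sigma|$. Therefore
\[
\{\psi,b\}\ge c\,\frac{\delta^2}{\delta^2+\psi_-^2}\,a_0^2|\sigma|^{2s}-C\delta|\sigma|^{2s}.
\]
Since $|b|\lesssim\delta|\sigma|^{2s+1}$, the left side of the identity is at most
\[
\big(C\delta|w_+|_{s+1}+C_\delta|w_+|_{s+1/2}\big)(N+E).
\]
Lemma \ref{l:wplus}, the sharp G\aa rding inequality and interpolation give
\begin{equation}\label{step1}
\operatorname{Re}\Big\langle\Op\Big(\frac{\delta^2}{\delta^2+\psi_-^2}a_0^2|\sigma|^{2s}\Big)w,w\Big\rangle\lesssim\delta N^2+C_\delta E^2 .
\end{equation}

\emph{Step 2.} Apply Lemma \ref{l:energy} to $w$, with $\nu=s$, $d=0$ and $b=(1-\psi_-^2)a_0^2|\sigma|^{2s-1}$. Now
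\[
-\Ham_{p_0}b=\big(2\mu_0\psi_-^2a_0^2+(1-\psi_-^2)(e_0^{\rm out}+e_0^{\rm in})\big)|\sigma|^{2s-1},
\]
and \eqref{Pw} gives $R_w\lesssim\|\chi_2w\|_{s-1}+E$. We put the incoming term and the $O(\eps)$ error in $e'$. After interpolation,
\begin{equation}\label{step2}
\operatorname{Re}\langle\Op(\psi_-^2a_0^2|\sigma|^{2s})w,w\rangle\lesssim(\eps+\gamma+\delta^3)N^2+C_\delta E^2 .
\end{equation}

\emph{Step 3.} We have $\delta^2/(\delta^2+\psi_-^2)+\psi_-^2/\delta^2\ge1$. Hence \eqref{N}, \eqref{step1} and \eqref{step2} imply
\[
N^2\lesssim\big(\delta+\delta^{-2}(\eps+\gamma)\big)N^2+C_\delta E^2 .
\]
Choose $\delta$ small, and then $\gamma$ and $\eps$. As $N$ is finite, we conclude that $N\lesssim E\lesssim\gamma^{-1/2}\|u\|_{C^0(r_0)}$. Sobolev embedding bounds $u-\D\Xi$ in $C^j$ on $\{r\ge r_2,\ |t-t_0|\le1\}$. Since $t_0$ is arbitrary, the proposition follows.
\end{proof}

\section{The extension of the stationary vector field}

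\subsection{Unique continuation on Kerr--Newman}
For $u=(h,\alpha)$ write $\iota_Yu=(h(Y,\cdot),\alpha(Y))$.

\begin{lemma}\label{l:holm}
Suppose that $\|u\|_{C^{11}(r_2)}<\infty$, that $\L_0u=0$ and $\iota_Yu=0$, and that $u=0$ for $r\ge R+3$. Then $u=0$ on $\{r\ge r_2\}$.
\end{lemma}
\begin{proof}
Let $\xi$ be non-null with $\xi(Y)\ne0$. Suppose that $\sigma_{\L_0}(\xi)u=0$ and $\iota_Yu=0$. By Lemma \ref{l:alg}(ii), $u=(\xi\otimes X+X\otimes\xi,\lambda\xi)$. Contracting twice with $Y$ gives $X(Y)=0$, and then $X=0$ and $\lambda=0$.

So $\xi$ is non-characteristic for the square fourth-order system $\L_0^*\L_0+\triangle^2\iota_Y^*\iota_Y$. Here $\triangle$ and the adjoints are Euclidean in any analytic chart. This system has analytic coefficients and annihilates $u$. Holmgren's theorem \cite[\S3.5]{Jo} now gives the following principle: an analytic function $f$ cannot have a local extremum on $\supp u$ at an interior point of the domain where $df$ is non-null and $Yf\ne0$.

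\emph{The exterior.} Suppose that $\supp u$ meets $\{r>r_+\}$. For small $\beta>0$, the function $r-\beta v^2$ attains its maximum on $\supp u$ at a point where $r-r_+$ is bounded below independently of $\beta$. There $\beta|v|=O(\sqrt\beta)$, so its differential is close to the non-null covector $dr$. This contradicts the principle. Hence $u=0$ for $r\ge r_+$.

\emph{The horizon.} We use a device from \cite[Proposition 4.1]{FRW}. In the Kruskal coordinates
\[
V=e^{\kappa v},\qquad U=(r_+-r)/V,\qquad\theta,\qquad \phi-\omega v,
\]
the pair $(g_0,H_0)$ extends analytically across $V=0$. We have
\[
\p_U=-VY,\qquad \p_V=(\kappa V)^{-1}\big(\p_v+\omega\p_\phi+\kappa(r-r_+)Y\big).
\]
For $0<V\le1$, each tensor index and each derivative therefore costs at most a factor $V^{-1}$.

By Taylor's formula at $r=r_+$, the $i$-th derivatives of $u$ in the original coordinates are $O(|UV|^{11-i})$, uniformly in $v$. So the Kruskal components have $i$-th derivatives $O(V^{9-2i})$ for bounded $U$. Extended by zero, $u$ is thus a $C^4$ solution near the sphere $U=V=0$. It is supported in $\{U,V\ge0\}$ and satisfies $\iota_{\p_U}u=0$.

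Near this sphere $d(U+V)$ is time-like. Apply the principle, with $\p_U$ in place of $Y$, at a minimum of $U+V$. It shows that $u=0$ for $U+V<c$, with $c>0$ depending only on $g_0$. The same holds for every translate of $u$ in $v$. Hence $u=0$ for $r>r_+-c^2/4$.

\emph{The interior.} In the remaining region $dr$ is uniformly time-like, and the argument with $r-\beta v^2$ applies again.
\end{proof}

\begin{lemma}\label{l:small}
Given $j_0$ and $\beta>0$, put $j=\max(j_0,11)+3$, and let $k$ be large and $\eps$ small. If $u\in C_b^\infty(\Omega)$ solves $\L u=0$ and vanishes for $r\ge R+3$, there is $\Xi\in\G$ with
\[
\|u-\D\Xi\|_{C^{j_0}(r_2)}\le\beta\|u\|_{C^j(r_2)} .
\]
\end{lemma}
\begin{proof}
Define $\mathcal Su=(X,\lambda)$ by integrating inward from $r=R+3$, with zero data and with the connection of $g_0$:
\[
2Yf=h(Y,Y),\qquad \nabla_YX_b-X_c\nabla_bY^c=h_{bc}Y^c-\p_bf,\qquad Y\lambda=\alpha(Y)-H_0(X,Y).
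\]
Since $\nabla_YY=0$, we get $X(Y)=f$, and so $\iota_Y(u-\D_0\mathcal Su)=0$. The operator $\mathcal S$ acts along radial lines, commutes with translations in $t$, and loses one derivative. As $\D-\D_0=O(\eps)$, it suffices to prove the bound for $u-\D_0\mathcal Su$.

Suppose that it fails. Then there are backgrounds with $\eps_n\to0$, and solutions with $\|u_n\|_{C^j(r_2)}=1$, such that $\|u_n-\D_0\mathcal Su_n\|_{C^{j_0}(r_2)}\geq\beta/2$. Translate in $t$ so that this norm is nearly attained at $t=0$. A subsequence converges locally in $C^{j-1}$ to a solution $u_\infty$ of $\L_0u_\infty=0$ with bounded derivatives. Then $u_\infty-\D_0\mathcal Su_\infty$ is nonzero and satisfies the hypotheses of Lemma \ref{l:holm}, a contradiction.
\end{proof}

\subsection{Proof of the Main Proposition}
The last two estimates lose the region $r_0\le r\le r_2$. We recover it by hyperbolic evolution.

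\begin{lemma}\label{l:int}
There is an absolute constant $j_0$ such that, if $u\in C_b^\infty(\Omega)$ solves $\L u=0$, then
\[
\|u-\D\Xi\|_{C^1(r_0)}\lesssim\|u\|_{C^{j_0}(r_2)}\quad\text{for some }\Xi\in\G .
\]
\end{lemma}
\begin{proof}
On $\{r_0\le r\le r_3\}$ the covector $dr$ is uniformly time-like. There we solve the wave system $\D^\dagger\D\Xi'=\D^\dagger u$ with zero Cauchy data on $r=r_3$. Then $u'=u-\D\Xi'$ satisfies $\L u'=0$ and $\D^\dagger u'=0$, so $Wu'=0$.

Use local energy estimates, finite speed of propagation and Sobolev embedding. They first bound $\Xi'$ on $\{r_2\le r\le r_3\}$ by $u$ on that region. They then bound $u'$ on $\{r_0\le r\le r_3\}$ by its Cauchy data. Each step loses a fixed number of derivatives. Take $\Xi=\chi_3(r)\Xi'$, with $\chi_3=1$ for $r\le r_2$ and $\chi_3=0$ near $r\ge r_3$.
\end{proof}

Let $u$ be as in the Main Proposition, and put
\[
[u]=\inf_{\Xi\in\G}\|u-\D\Xi\|_{C^1(r_0)}<\infty .
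\]
Suppose that $[u]>0$, and choose $\Xi\in\G$ with $\|u-\D\Xi\|_{C^1(r_0)}\le2[u]$. Since $u=0$ for $r\ge R+1$, \eqref{korn} gives $\|\Xi\|_{C^2(R+1)}\lesssim[u]$. Cutting off $\Xi$ between $R+1$ and $R+2$, we obtain a representative of $u$ modulo $\D\G$ which vanishes for $r\ge R+2$ and has $C^1(r_0)$ norm $\lesssim[u]$.

Apply in turn Proposition \ref{p:reg}, Lemma \ref{l:small} and Lemma \ref{l:int}. We get $[u]\le C\beta[u]$, with $C$ independent of $\beta$. This is impossible for small $\beta$.

Thus $[u]=0$. By \eqref{korn} a minimizing sequence converges in $C^2$ to some $\Xi$ with $\D\Xi=u$. By \eqref{prol}, $\Xi$ lies in $C_b^\infty$ and vanishes for $r\ge R+1$. \qed

\medskip
We record the consequence for symmetries.

\begin{proposition}\label{p:ext}
Suppose that $\D\Xi=0$ on $\{r>R\}$, with $X$, $\nabla X$ and $\lambda$ bounded on $\{R<r<R+1\}$. Then $\Xi$ extends to a solution of $\D\Xi=0$ in $C_b^\infty(\Omega)$.
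\end{proposition}
\begin{proof}
By \eqref{prol}, $\Xi\in C_b^\infty$ on $\{r>R\}$. Let $\chi_4(r)$ vanish near $r\le R$ and equal $1$ near $r\ge R+1$. The Main Proposition applies to $u=\D(\chi_4\Xi)$ and gives $u=\D\Xi'$. Then $\chi_4\Xi-\Xi'$ is annihilated by $\D$. It equals $\Xi$ for $r\geq R+1$, and hence for $r>R$ by \eqref{prol}.
\end{proof}

\subsection{The extension of $T$}
We may assume that $R'>R$. To reach $r=R$ we use the following result.

\begin{theorem}[Giorgi \cite{Gi}]\label{t:giorgi}
In a smooth Einstein--Maxwell space-time, let $O=\{f>0\}$ near a point where $f=0$ and $df\ne0$. Suppose that $\nabla^2f(X,X)>0$ at this point for all null $X\ne0$ with $Xf=0$. Then every symmetry on $O$ extends to a symmetry near the point.
\end{theorem}

Extend $T$ to $\{r>R\}$ by integrating \eqref{prol}, with $h=0$, along radial lines. Suppose that the support of $(\Lie_Tg,\Lie_TH)$ is not empty. For small $\beta$, the function $r-\beta v^2$ attains its maximum on this support at a point with $R<r\le R'$. By the choice of $R$, its level set satisfies the convexity condition there.

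Theorem \ref{t:giorgi} gives a symmetry near this point. It agrees with $T$, since both solve the same ODE along radial lines. This is a contradiction, so $T$ is a symmetry on $\{r>R\}$.

Next apply \eqref{prol} to $X=T-\p_t$. Here $h=-\p_t(g-g_0)$, so $\nabla h=O(\eps r^{-3})$. The curvature is $O(r^{-3})$ and the Christoffel symbols are $O(r^{-2})$. Let $n(r)$ be the supremum of $|X|+r|\nabla X|$ outside radius $r$. By $\mathbf A_1$ it tends to zero. Integrating twice from infinity gives $n(r)\lesssim(n(r)+\eps)/r$. We absorb for large $r$, and use Gronwall's inequality on the remaining bounded range. This gives
\begin{equation}\label{Tclose}
|T-\p_t|+r|\p T|\lesssim\eps/r .
\end{equation}

The form $\iota_TH$ is closed and $O(r^{-2})$. Hence $\lambda=\int_r^\infty H(T,Y)\,dr$, taken along radial lines, is bounded and satisfies $d\lambda=-\iota_TH$. Proposition \ref{p:ext} now extends $T$ to a symmetry on $\Omega$. The same integration proves \eqref{Tclose} on all of $\Omega$. This is the first assertion of the Main Theorem.

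\section{The construction of rotational symmetry}

It remains to identify the stationary solution. We first find a region on which symmetries are complete.

If $q\ne0$, the complex quadratic invariant of $H_0$ is a nonzero constant times $(r+ia\cos\theta)^{-4}$, for a suitable orientation. If $q=0$, the complex quadratic Weyl invariant of $g_0$ is a nonzero constant times $(r+ia\cos\theta)^{-6}$. By $\mathbf A_2$, the corresponding invariant of $(g,H)$ differs from this by a factor $1+O(\eps)$. Taking the appropriate root and its real part, we obtain a smooth function $y$ with
\[
y=r(1+O(\eps)),\qquad Yy=1+O(\eps),
\]
which is annihilated by every symmetry. Every symmetry in $C_b^\infty$ is therefore complete on the connected open set $\M=\{y>r_1\}$.

\subsection{The event horizon}
\begin{lemma}\label{l:hor}
There is a smooth function $f(v,\theta,\phi)$, of size $O(\eps)$ in $C^3$, such that $\E=\{r>r_++f\}$. The horizon $\mathcal H^+=\{r=r_++f\}$ is null, and its generators are incomplete to the past.
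\end{lemma}
\begin{proof}
Put $z=r-r_+-f$. For small $f$ and $df$, the condition $p(dz)=0$ on $\{z=0\}$ can be solved for $\p_vf$. It takes the form
\[
(\p_v+\omega\p_\phi)f=\kappa f+O\big(\eps+|f|^2+|\nabla_{S^2}f|^2\big),
\]
where the remainder is a smooth function of $(v,\theta,\phi,f,\nabla_{S^2}f)$.

Solve this equation backward from $f=0$ at $v=n$. The field $\p_\phi$ preserves the round metric. So along the backward characteristics, for $i\le4$ and small $\|f\|_{C^4}$,
\[
-\frac d{dv}|\nabla_{S^2}^if|\le-\kappa|\nabla_{S^2}^if|+C\big(\eps+\|f\|_{C^4(S^2)}^2\big).
\]
By continuity, $\|f\|_{C^4(S^2)}\lesssim\eps$ for all $v\le n$. Letting $n\to\infty$ along a subsequence gives a global solution of size $O(\eps)$ in $C^3$.

Near $r_+$ we have $Y(p(dz))=\Delta'(r)+O(\eps)>0$. Away from $r_+$, $p(dz)$ has the sign of $\Delta$. Thus $p(dz)$ has the sign of $z$, uniformly in $t$. Future causal curves cannot leave $\{z\le0\}$, and from every point with $z>0$ a future time-like curve reaches $\M^{end}$. Every point also lies in $I^+(\M^{end})$, as one sees by following an ingoing time-like curve. Hence $\E=\{z>0\}$, and $T$ is tangent to $\mathcal H^+$.

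The generator field $L=\nabla z$ satisfies $\nabla_LL=\frac12\nabla(g^{-1}(dz,dz))=\kappa'L$. Both $\kappa'$ and $Lt$ are bounded above and below by positive constants. So the generators are complete to the future and incomplete to the past.

By Raychaudhuri's equation and future completeness, the expansion is non-negative. The flow of $T$ maps a cross-section to later ones of equal area, so the expansion vanishes. The section $\mathcal H^+\cap\{t=0\}$ is then a $C^3$ marginally trapped surface in a smooth space-like slice. By elliptic regularity it is smooth, and so is its orbit $\mathcal H^+$ under $T$.
\end{proof}

Recall from \cite[Definition 1.2]{Co} that a stationary asymptotically flat space-time is \emph{$I^+$-regular} if three conditions hold:
\begin{itemize}
\item $T$ is complete;
\item $\E$ is globally hyperbolic;
\item $\E$ contains a connected acausal space-like hypersurface, whose closure is the union of a compact set and the asymptotic end, and whose boundary meets each generator of $\mathcal H^+$ exactly once.
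\end{itemize}
They hold in $\M$. Indeed, $t$ is a time function and causal curves have bounded coordinate speed. A causal curve between two points of $\E$ stays in $\E$, so causal diamonds are compact. For the hypersurface we take $\E\cap\{t=0\}$. After a duality rotation of $H$, which changes neither $g$ nor the symmetries, we may also assume that the magnetic charge vanishes.

\subsection{The rotational symmetry}
We use two known results. The first is local rigidity.

\begin{theorem}[\cite{MI,FRW,Yu}]\label{t:hawking}
Let a smooth, strongly causal, stationary, asymptotically flat Einstein--Maxwell space-time be the future of its end. Suppose that its event horizon $\mathcal H^+\simeq\mathbb R\times S^2$ is smooth, with past incomplete generators. Then there are $\tau>0$ and a symmetry $K$ near $\mathcal H^+$, tangent to the generators, such that $[T,K]=0$ and the time-$\tau$ flows of $T$ and $K$ agree on $\mathcal H^+$.
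\end{theorem}

This statement is assembled from the references as follows. Proposition 2.1 and Theorem 3.1 of \cite{FRW} give $\tau$, and a generator field with constant positive surface gravity whose time-$\tau$ flow is that of $T$. Their Proposition 4.1 embeds a neighborhood of $\mathcal H^+$ in a solution with a non-expanding bifurcate horizon. All generators have the same period, so this construction is global over the sphere. Theorem 1.1 of \cite{Yu} gives a symmetry $K$ in a full neighborhood of the bifurcation sphere. It is a boost there, so a constant multiple of it equals the generator field on $\mathcal H^+$.

A $\tau$-periodic generator field with given positive surface gravity is unique, and hence is invariant under $T$. A Killing field that vanishes on a hypersurface is zero, so $[T,K]=0$. The flow of $T$ then spreads $K$ along $\mathcal H^+$.

The second result is the classical uniqueness theorem. Its non-rotating case uses the staticity theorem of Sudarsky and Wald \cite{SW}.

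\begin{theorem}[{\cite[\S3]{CCH}, \cite[\S\S3--7]{Co}}]\label{t:class}
Consider an $I^+$-regular stationary Einstein--Maxwell space-time with a connected non-degenerate horizon. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $T$ and a second symmetry generate an action of $\mathbb R\times U(1)$;
\item[(b)] $T$ is tangent to the generators of the horizon and is time-like in $\E$.
\end{itemize}
Then $\E$ is isometric to the domain of outer communication of a non-extremal Kerr--Newman space-time.
\end{theorem}

By $\mathbf A_2$ and \eqref{Tclose},
\begin{equation}\label{mono}
Y\big(\rho^2g(T,T)\big)=-\Delta'(r)+O(\eps)<0\qquad\text{on }\overline\E .
\end{equation}
Put $Z=T-K$ near $\mathcal H^+$. If $Z=0$, then $g(T,T)=0$ on $\mathcal H^+$, and $T$ is time-like in $\E$ by \eqref{mono}. This is case (b).

Suppose that $Z\not\equiv0$. We carry $Z$ to infinity through the region where $T$ is time-like, starting from a pole as in \cite[\S1.4.2]{Al}, and bring it back by Proposition \ref{p:ext}.

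The vector field induced by $T$ on the sphere of generators has a zero. So there is a point $o\in\mathcal H^+$ at which $T$ is tangent to the generator. There $g(T,T)=0$ and $H(T,Z)=0$. By \eqref{mono}, $T$ is time-like on the open radial ray from $o$ to infinity.

Let $\mathcal U$ be the simply connected union of $\{r>R/2\}$ and a thin tube around this ray, with $T$ time-like on $\mathcal U$. The solution is analytic on $\mathcal U$ in suitable charts \cite{Tod}. By Nomizu's theorem \cite{No}, $Z$ continues from the beginning of the tube to a Killing field on $\mathcal U$. The identities $\Lie_ZH=0$ and $[T,Z]=0$ persist by analyticity.

These identities make $H(T,Z)$ constant, and the constant is zero by its value at $o$. A potential $\lambda_Z$ with $d\lambda_Z=-\iota_ZH$ on $\{r>R/2\}$ is therefore invariant under $T$.

The orbits of $T$ through $\{R<r<R+1\}$ preserve $y$. Hence they stay in $\{R/2<r<2R\}$, and they cross $t=0$. The flow preserves $Z$, $\lambda_Z$ and the Riemannian metric $g+2|g(T,T)|^{-1}T^\flat\otimes T^\flat$, which is uniformly equivalent to the Euclidean metric on these orbits. Thus $Z$, $\nabla Z$ and $\lambda_Z$ are bounded on $\{R<r<R+1\}$.

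By Proposition \ref{p:ext}, $Z$ extends from $\{r>R\}$ to a symmetry in $C_b^\infty(\Omega)$. It is complete on $\M$ and commutes with $T$. By \eqref{prol} it agrees with the continued field along the tube, and so with $T-K$ near $\mathcal H^+$.

Its time-$\tau$ flow is an isometry of $\M$ which fixes $\mathcal H^+$ pointwise. Such an isometry has identity differential on $\mathcal H^+$, and hence is the identity. So $Z$ generates a rotation, and we are in case (a). Theorem \ref{t:class} completes the proof of the Main Theorem. \qed

\end{document}
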